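# The $\hbar$-Riemann–Hilbert correspondence without summability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an $\hbar$-Riemann–Hilbert correspondence on every complex manifold. Over a Novikov-type ring of subexponential sequences, taking solutions is an equivalence from a category of coherent complexes over $\hbar$-differential operators of infinite order onto the finite objects of Tamarkin's category.

Every holonomic system of $\hbar$-differential or $\hbar$-difference equations defines an object of the first category. For a holonomic module, the solution sheaf is a sheaf quantization of the semiclassical support, and its microlocal rank is the multiplicity. No summability, regularity or genericity is assumed.

## 1 Introduction

A complex Lagrangian subvariety $\Lambda\subset T^*X$ has two kinds of quantization. The first is a module over the ring $\mathcal D_X^\hbar$ of $\hbar$-differential operators whose reduction modulo $\hbar$ is supported on $\Lambda$. The second is a *sheaf quantization*: a sheaf on $X\times\mathbb R_t$ whose non-conic microsupport, in the sense of Tamarkin [Tam18], is $\Lambda$.

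Kuwagaki [Kuw20] passed from the first kind to the second for Schrödinger operators on a Riemann surface, at a generic phase of $\hbar$, by gluing Borel-summed WKB solutions. He found that such sheaves live over the Novikov ring, and he predicted that they are the values of an $\hbar$-Riemann–Hilbert functor. Kontsevich and Soibelman [KoS24] conjecture more broadly that holonomic deformation quantization modules form a category equivalent to the Fukaya category, in which real Lagrangian branes are allowed.

The closest earlier result is the equivalence of [Kuw22]. It concerns modules that are WKB-regular and summable, and Lagrangians that are algebraic. Summability is an axiom there, verified for flat connections satisfying a semisimplicity condition. The extension to difference equations is raised as a problem. The correspondences of [DGS11, Was02, CKNS24] are formal in $\hbar$ or microlocal, so they do not see the terms $e^{-c/\hbar}$.

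In this paper we prove a correspondence that needs none of these hypotheses. We give up asymptotic expansions and keep only exponential growth rates.

Fix any sequence $\hbar_j\to0$, with limiting phase $e^{i\theta}$ along an ultrafilter. The sequences of subexponential growth in $1/|\hbar_j|$ form a valuation ring $R$ with residue field $k$. Its completion $\hat R$ contains the Novikov ring, with $T=e^{-1/|\hbar|}$. Let $\mathcal O^\circ$ be the sheaf of subexponential sequences of holomorphic functions. Sheaves of $R$-modules on $X$, taken modulo negligible ones, form the $R$-linear version $\mu_R(T^*X)$ of Tamarkin's category. We call an object *finite* if its pairings with compactly supported test objects are almost finitely generated (Definition 2.2).

**Theorem 1.1.** *Let $X$ be a complex manifold of dimension $n$. Let $M$ be a coherent $\mathcal D^\hbar_X$-module without $\hbar$-torsion such that $\Lambda=\operatorname{supp}(M/\hbar M)$ has dimension $n$. Then*
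$$\operatorname{Sol}(M)=R\mathcal Hom_{\mathcal D^\hbar_X}(M,\mathcal O^\circ)$$
*is a finite sheaf quantization of $e^{-i\theta}\Lambda$. At a generic point of a component along which $M/\hbar M$ has multiplicity $m$, its microstalk is $k^m[-n]$.*

The variety $\Lambda$ may be singular, and it need not be finite over $X$. The phase may lie on a Stokes ray. Theorem 6.2 is a more general statement, which includes difference and $q$-difference equations.

Let $\mathcal D^\circ$ be the sheaf of operators of infinite order acting on $\mathcal O^\circ$ (Definition 3.2). A complex of $\mathcal D^\circ$-modules is *coherent* if its reduction modulo $T$ is locally a bounded complex of finite free modules, up to negligible objects.

**Theorem 1.2.** *The functor $S(P)=P\otimes_{\mathcal D^\circ}\mathcal O^\circ$ is an equivalence between the following two categories, both taken modulo negligible objects:*

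1. *the coherent bounded complexes $P$ of right $\mathcal D^\circ$-modules such that $S(P)$ is finite;*
2. *the finite objects of $\mu_R(T^*X)$.*

The second category contains all $\mathbb R$-constructible sheaves and their twists by real functions (Lemma 2.3). Real Lagrangians therefore occur in the correspondence, as the Kontsevich–Soibelman conjecture requires. Combining the two theorems gives the following.

**Corollary 1.3.** *Let $M,N$ be as in Theorem 1.1, or more generally holonomic $\hbar$-systems. Write $M^\circ,N^\circ$ for their extensions of scalars to $\mathcal D^\circ$. Then the natural map*
$$R\mathrm{Hom}_{\mathcal D^\circ}(M^\circ,N^\circ)\to R\mathrm{Hom}(\operatorname{Sol}N,\operatorname{Sol}M)$$
*has negligible cone.*

For connections on a compact manifold, the enlargement of the ring of operators has no effect on morphisms.

**Corollary 1.4.** *Let $X$ be compact, and let $M,N$ be holomorphic flat $\hbar$-connections. At every phase,*
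$$\mathrm{Hom}_{\mu_R(T^*X)}(\operatorname{Sol}N,\operatorname{Sol}M[i])\cong\hat R\otimes_{\mathbb C[\hbar]}\mathrm{Ext}^i_{\mathcal D^\hbar_X}(M,N).$$
*In particular, these groups are free over $\hat R$.*

The proofs study the solution complex through small windows in phase space. Seen through a window, a system becomes a sequence of finite matrices. Finiteness means that boundedly many of their singular values are exponentially small, and this gives full faithfulness (§4). Conversely, Fourier inversion approximates a finite sheaf by systems of bounded rank, and a diagonal argument produces a limit system (§5). For a holonomic system we control the windows by a perturbation series truncated at order $1/|\hbar|$ (§6).

**Remark 1.5.** Several ideas come from earlier work. Ultrafilter limits were introduced into WKB problems in [KNPS15]. The use of exponential growth conditions to define a solution functor is from [Kuw22]. Reconstruction through local cohomology along the diagonal follows the theory of $\mathcal D^\infty$-modules [KK81, Meb84]. Weighted spaces modulo exponentially small functions are those of [Sjö82]. The Fourier transform is Tamarkin's [Tam18], and approximation by iterated cones appears in [GV24]. Systems of infinite order with real constructible solution sheaves were found in [SKK84].

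**Remark 1.6.** We work along one sequence $\hbar_j$, whereas [Kuw22] works on sectors, so the two theorems have different coefficient rings. We do not treat wall-crossing in $\theta$ or the comparison with Floer theory. The modules produced in §5 have infinite order in general. We do not determine which sheaves come from $\mathcal D_X^\hbar$-modules.

### Notation

1. (Sequences) We fix nonzero complex numbers $\hbar_j\to0$ and a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Limits in $j$ are taken along $\omega$, and "almost all $j$" refers to $\omega$. Sequences that agree for almost all $j$ are identified, and the index is often dropped. We put $h_j=|\hbar_j|$ and $e^{i\theta}=\lim\hbar_j/h_j$.
2. (Growth) We put $\ell(a)=\lim h_j\log|a_j|$. A sequence is *subexponential* if $\ell(a)\le0$.
3. (Diagonal argument) Suppose each of the conditions $\mathsf P_1,\mathsf P_2,\dots$ holds for almost all $j$. Let $l(j)$ be the largest $l\le j$ such that $\mathsf P_1,\dots,\mathsf P_l$ hold at $j$. Then $l(j)\to\infty$.
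4. (Category) Derived categories are dg-enhanced. Tensor products are derived, and are over $R$ unless indicated. We write $A/T^c$ for the cone of $T^c\colon A\to A$.
5. (Coordinates) $X$ is a complex manifold of dimension $n$. We identify its holomorphic and real cotangent bundles by the real part. On $\mathbb C^n$ we put $ax=\sum a_ix_i$ and $a\cdot x=\operatorname{Re}(ax)$. The polydisc of radius $r$ is $\Delta_r$.

## 2 Microlocal category

This section sets up the topological side of the correspondence.

### 2.1 Coefficients

Let $R$ be the ring of subexponential sequences of complex numbers, and put $T^c=(e^{-c/h_j})$. Since $\omega$ is an ultrafilter, $R$ is a valuation ring with maximal ideal $\mathfrak m=\{\ell<0\}=\bigcup_{c>0}T^cR$. In particular, torsion-free $R$-modules are flat. We put $k=R/\mathfrak m$ and $\hat R=R/\bigcap_cT^cR$. The ring $\hat R$ is a valuation ring with value group $\mathbb R$, and it is complete by the diagonal argument.

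The complex $\mathfrak e=\mathfrak m\otimes(R[1/T]/R)[-1]$ maps to $R$ and satisfies $\mathfrak e\otimes\mathfrak e\cong\mathfrak e$. A complex $A$ of sheaves of modules over an $R$-algebra is *negligible* if $\mathfrak e\otimes A=0$, or equivalently $\mathfrak m\otimes A/T=0$. By idempotence, this is also equivalent to $R\mathcal Hom_R(\mathfrak e,A)=0$. Hence negligibility can be checked on stalks. It is preserved by tensor products, by inverse images and by $\iota^!$ for closed embeddings $\iota$.

We write $\approx$ for isomorphism in the quotient by negligible objects. Morphisms in the quotient are
$$\mathrm{Hom}(\mathfrak e\otimes A,B)=H^0R\mathrm{Hom}_R(\mathfrak e,R\mathrm{Hom}(A,B)).\tag{2.1}$$
We define $\mu_R(T^*X)$ as the quotient of $D^b(R_X)$. With the Novikov ring in place of $R$, this construction gives the equivariant Tamarkin category of [Kuw20], up to almost equivalence [Kuw24]. Our proofs do not use that fact.

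An object is *torsion* if it is killed by a power of $T$. A morphism is an *$\varepsilon$-isomorphism* if its cone is killed by $T^\varepsilon$. These constants add under composition, and $T^\varepsilon$ is a $2\varepsilon$-isomorphism. If $f\colon A\to B$ is an $\varepsilon$-isomorphism, then $T^\varepsilon g$ factors through $f$ for every morphism $g$ to $B$.

**Lemma 2.1.** *Let $H_1\to H\to H_2$ be a distinguished triangle, and let $f_i\colon H_i'\to H_i$ be $\varepsilon$-isomorphisms. There is a morphism $e\colon H_2'[-1]\to H_1'$ such that, for every $\eta\ge0$, there is a $(4\varepsilon+2\eta)$-isomorphism $\operatorname{Cone}(T^\eta e)\to H$.*

*Proof.* Let $\partial\colon H_2[-1]\to H_1$ be the connecting morphism, and choose $e$ with $f_1e=T^\varepsilon\partial f_2$. The identity $f_1\circ T^\eta e=\partial\circ T^{\varepsilon+\eta}f_2$ gives a morphism of cones. Its cone is an extension of $\operatorname{Cone}(f_1)$ and $\operatorname{Cone}(T^{\varepsilon+\eta}f_2)$. ∎

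A torsion $R$-module $J$ is *almost finite* if, for each $\varepsilon>0$, the submodule $T^\varepsilon J$ lies in a finitely generated one. Every ideal of $\hat R$ is principal up to $T^\varepsilon$, so every submodule of $\hat R^m$ is finitely generated up to $T^\varepsilon$. It follows that almost finite modules are closed under subquotients and extensions. By the Smith normal form, each of them receives an $\varepsilon$-isomorphism from a finite sum of modules $R/T^b$, for every $\varepsilon$.

A bounded torsion complex is called almost finite if its cohomology modules are. This holds whenever, for every $\varepsilon$, the complex receives an $\varepsilon$-isomorphism from an almost finite complex.

### 2.2 Weights and windows

For a continuous function $u$ on a manifold, let $\mathfrak m(u)$ be the subsheaf of the constant sheaf $R[1/T]$ with stalks $\{a:\ell(a)<u(x)\}$. We put $F(u)=F\otimes\mathfrak m(u)$. Then $\mathfrak m(u)\otimes\mathfrak m(v)=\mathfrak m(u+v)$, and $T^c$ identifies $\mathfrak m(u)$ with $\mathfrak m(u-c)$.

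The sheaf $\mathfrak m(u)$ is generated by the sections $T^{-v}$ on the sets $\{u>v\}$. Hence:

(∗) $\mathfrak m(u)$ is a filtered union of finite iterated extensions of sheaves $J_{\{u>v\}}$, where $J$ is an $R$-module and $v\in\mathbb R$.

A *window* is a sheaf $W=\mathfrak m(u_1)/\mathfrak m(u_2)$, where the weights $u_2\le u_1$ agree outside a compact set. Its *height* is $\max(u_1-u_2)$. On $\mathbb C^n$, its *slope* is the larger of the Lipschitz constants of $u_1$ and $u_2$. We put
$$\langle F,W\rangle=R\Gamma_c(X,F\otimes W).$$
This vanishes when $F$ is negligible, and it is unchanged by $\mathfrak m\otimes-$.

**Definition 2.2.** An object $F\in\mu_R(T^*X)$ is *finite* if $\langle F,W\rangle$ is almost finite for every window $W$.

**Lemma 2.3.** *Finiteness is local on $X$, and can be checked on windows with smooth weights. If $Z$ is locally closed and subanalytic and $u$ is continuous, then $R_Z(u)$ is finite.*

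*Proof.* For a partition of unity $(\chi_i)$, the weights $u_2+\sum_{i\le m}\chi_i(u_1-u_2)$ filter $W$ by windows with small supports. Changing the weights by at most $\varepsilon$ changes $W$ by an $O(\varepsilon)$-isomorphism. This proves the first assertion.

For the second, triangulate a compact neighborhood of the support of $W$ compatibly with $Z$. Take the triangulation so fine that $u,u_1,u_2$ vary by less than $\varepsilon$ on each simplex. The skeleta filter $\langle R_Z(u),W\rangle$ in $2n+1$ steps. Each open simplex in $Z$ contributes a summand that receives an $O(\varepsilon)$-isomorphism from a shift of some $\mathfrak m/T^b\mathfrak m$. The number of steps does not depend on $\varepsilon$, so Lemma 2.1 applies. ∎

### 2.3 Fourier inversion

Let $G$ be a bounded torsion complex with compact support on $\mathbb C^n$. Put $\hat G_a=R\Gamma(\mathbb C^n,G(a\cdot y))$. Let $A_c\subset\mathbb C^n=\mathbb R^{2n}$ be the open cube $(-c,c)^{2n}$. On $\mathbb C^n_x\times\mathbb C^n_y\times A_c$, pull back $G$ from the variable $y$ and tensor it with $\mathfrak m(a\cdot(y-x))[2n]$. Let $G_c$ be the proper direct image of this complex to $\mathbb C^n_x$. Inclusions of cubes give morphisms $G_c\to G_{c'}$ for $c<c'$.

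A *block* is a finite direct sum of sheaves $(R/T^b)\otimes\mathfrak m(-a\cdot x)$. Blocks are finite by Lemma 2.3.

**Lemma 2.4.**

1. *$\operatorname{colim}_cG_c\cong\mathfrak m\otimes G$.*
2. *If $W$ has slope less than $c$, then $\langle G_c,W\rangle\cong\langle G,W\rangle$.*
3. *If $\hat G_a=0$ for all $a\in A_c$, then $G_c=0$.*
4. *Suppose $\hat G_a$ is almost finite for all $a\in A_c$, and let $U$ be bounded and open. For every $\varepsilon>0$, the complex $G_c|_U$ receives an $\varepsilon$-isomorphism from an iterated extension of at most $L$ blocks, shifted by at most $L$. Here $L$ depends only on $n$ and on the degrees in which $G$ has cohomology.*

*Proof.* (1) Integrate first over $a$. The set $\{a\in A_c:a\cdot z>v\}$ is open and convex, and it is nonempty exactly when $v<c\|z\|_1$. By (∗), the proper direct image of $\mathfrak m(a\cdot z)[2n]$ is therefore $\mathfrak m(c\|z\|_1)$. The union over $c$ of the sheaves $\mathfrak m(c\|y-x\|_1)$ equals $\mathfrak m$ on the diagonal and $R[1/T]$ elsewhere. Since $G\otimes R[1/T]=0$, the claim follows.

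(2) The complex $\langle G_c,W\rangle[-2n]$ is the compactly supported cohomology of a complex on $A_c$ with stalks $\hat G_a\otimes\langle\mathfrak m(-a\cdot x),W\rangle$. Suppose $|a|$ exceeds the slope of $W$. Then the functions $w_i=u_i-a\cdot x$ are strictly decreasing along a common direction. So each set $\{w_2\le v<w_1\}$ is fibered in half-open intervals and has no compactly supported cohomology. By (∗), the stalk at $a$ vanishes. Thus $\langle G_c,W\rangle$ does not change when $c$ increases, and we apply (1).

(3) Integrate first over $y$.

(4) Subdivide $A_c$ into small open cubical cells $\sigma$, and choose $a_\sigma\in\sigma$. The skeleta filter $G_c$ in $2n+1$ steps, each of which is a direct sum over cells. If the mesh is small, then $a\cdot(y-x)$ is uniformly close to $a_\sigma\cdot(y-x)$ on $U\times\operatorname{supp}G\times\sigma$. So the summand of $\sigma$ receives an $\varepsilon$-isomorphism from $\hat G_{a_\sigma}\otimes\mathfrak m(-a_\sigma\cdot x)[2n-\dim\sigma]$.

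Now filter the complexes $\hat G_{a_\sigma}$ by their cohomology modules, which lie in a fixed range of degrees. Approximate these modules by finite sums of modules $R/T^b$. Lemma 2.1, applied a bounded number of times, gives the result with $O(\varepsilon)$ in place of $\varepsilon$. ∎

### 2.4 Non-conic microsupport

For $F\in D^b(R_X)$, let $F^\natural$ be the pull-back of $F$ to $X\times\mathbb R_t$, tensored with $\mathfrak m(-t)[1]$. Multiplication by $T^c$ makes $F^\natural$ equivariant under translations in $t$, as in [Kuw20]. We put
$$\mu\mathrm{supp}(F)=\{(x,\xi):(x,0;\xi,1)\in\mathrm{SS}(F^\natural)\},$$
and we call $F$ a *sheaf quantization* of this closed set. For a holomorphic function $\varphi$ near $x_0$, the *microstalk* at $(x_0,d\varphi(x_0))$ is
$$m_\varphi(F)=\big(R\Gamma_{\{t+\operatorname{Re}\varphi\ge0\}}F^\natural\big)_{(x_0,-\operatorname{Re}\varphi(x_0))}.$$
The sheaf $F(u)^\natural$ is the pull-back of $F^\natural$ by $(x,t)\mapsto(x,t-u(x))$. Hence $\mu\mathrm{supp}\,F(u)=\mu\mathrm{supp}(F)-du$ for smooth $u$, and $m_\varphi(F)=m_0(F(\operatorname{Re}\varphi))$.

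**Lemma 2.5.** *Let $W'$ be a window on $\mathbb C^n$ that equals $\mathfrak m/T^\varepsilon\mathfrak m$ on a neighborhood $V$ of $0$.*

1. *Suppose $\langle F,W'(a\cdot x)\rangle$ is zero, respectively almost finite, for all $a\in A_c$. Then so is $\langle F,W\rangle$, for every window $W$ supported in $V$ with height at most $\varepsilon$ and slope less than $c$.*
2. *In the first case, $(0,0)\notin\mu\mathrm{supp}(F)$.*
3. *If $\langle F,W'(a\cdot x)\rangle=0$ for a dense set of $a\in\mathbb C^n$, then $F$ is negligible on $V$.*

*Proof.* Put $G=F\otimes W'$.

(1) By Lemma 2.4, $\langle G,W\rangle$ is zero, respectively almost finite. Since $T^\varepsilon$ kills $W$, we have $W'\otimes W\cong W\oplus W[1]$. So $\langle F,W\rangle$ is a direct summand of $\langle G,W\rangle$.

(2) Let $\gamma=\{t\le-c'|x|\}$ with $0<c'<c$. By [KS90, Proposition 5.1.1], it suffices to find $\eta>0$ with the following property. For all $z$ near the origin, restriction from $(z+\gamma)\cap\{t\ge-\eta\}$ to $(z+\gamma)\cap\{t=-\eta\}$ is an isomorphism on the cohomology of $F^\natural$.

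By (∗), the cohomology of $\mathfrak m(-t)$ on a compact interval is its stalk at the upper endpoint. Write $z=(x_1,t_1)$ and project to $X$. The cone of the restriction is then a shift of $\langle F,W\rangle$, where $W$ has weights $u_2=c'|x-x_1|-t_1$ and $u_1=\max(u_2,\eta)$. It vanishes by (1) when $\eta$ and $z$ are small.

(3) Nearby values of $a$ give complexes $\hat G_a$ that are $\eta$-isomorphic with $\eta$ small. So all $\hat G_a$ vanish. By Lemma 2.4 (1) and (3), $\mathfrak m\otimes G=0$. ∎

In particular, $\mu\mathrm{supp}(F)$ depends only on the class of $F$ in $\mu_R(T^*X)$.

## 3 Subexponential functions and operators

We now introduce the differential side and the two functors of the correspondence.

### 3.1 Functions

Let $\mathcal O^\circ$ be the sheaf associated with the presheaf of sequences $f_j\in\mathcal O(U)$ such that $\sup_U|f_j|$ is subexponential. It is flat over $R$. A section of $\mathcal O^\circ(u)$ over a compact set is a sequence defined on a neighborhood, on which $\ell(\sup|f_j|e^{-u/h_j})<0$.

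**Lemma 3.1.**

1. *Let $Z$ be a closed polydisc, some of whose radii may be zero. If $u$ is continuous and plurisubharmonic near $Z$, then $H^i(Z,\mathcal O^\circ(u))=0$ for $i>0$.*
2. *If $U$ is a pseudoconvex open subset of an affine space, then $H^i(U,\mathcal O^\circ)=0$ for $i>0$.*

*Proof.* Define $\mathcal C^\circ$ in the same way from smooth functions, requiring every derivative to be subexponential. The sheaves of forms with coefficients in $\mathcal C^\circ$ or $\mathcal C^\circ(u)$ are fine.

Let $u$ be smooth and plurisubharmonic near the closure of a bounded pseudoconvex domain, and let $g$ be a $\bar\partial$-closed form there. Take the solution of $\bar\partial f=g$ that is minimal in $L^2(e^{-2u/h})$. By [Hör90, Theorem 4.4.2], $\|f\|\le C\|g\|$ with $C$ independent of $h$. The weighted adjoint of $\bar\partial$ kills $f$. Interior elliptic estimates on balls of radius $h$ then bound each weighted derivative of $f$, on compact subsets, by a power of $1/h$ times finitely many weighted derivatives of $g$.

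With $u=0$, this shows that the Dolbeault complex resolves $\mathcal O^\circ$. By flatness, its twist resolves $\mathcal O^\circ(u)$. A section of $\mathcal C^\circ(u)$ over $Z$ satisfies its bounds with the weight $u-\delta$ for some $\delta>0$. So we may replace $u$ by a smooth approximation, and (1) follows.

For (2), exhaust $U$ by pseudoconvex domains $U_l\Subset U_{l+1}$. Let $g$ be a closed form on $U$, represented on $U_{l+1}$ by a sequence $g^{(l)}$. Let $\mathsf P_l$ be the following condition on $j$: the form $g_j^{(l)}$ is closed, it extends $g_j^{(l-1)}$, and it has a primitive on $U_l$ of $C^l$-norm at most $e^{1/(lh_j)}$. This holds for almost all $j$. The primitives with $l=l(j)$ define a primitive of $g$ on $U$. ∎

### 3.2 Operators

An operator of *size* $C$ and *range* $r$ is a series
$$P=\sum_\alpha b_\alpha(x)\frac{\partial^\alpha}{\alpha!},\qquad b_\alpha\text{ holomorphic},\quad|b_\alpha|\le Cr^{|\alpha|}.$$
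By Cauchy's inequalities, $|Pf(x)|\le2^nC\sup_{x+\Delta_{2r}}|f|$. Conversely, a linear operator with $|Pf(x)|\le C\sup_{x+\Delta_r}|f|$ has this form, with $b_\alpha(x)=P((\,\cdot-x)^\alpha)(x)$. So the following classes are stable under composition and changes of coordinates.

**Definition 3.2.** The sheaf $\mathcal D^\circ$ consists locally of the sequences of operators with subexponential size and with range tending to $0$. Its subsheaf $\mathcal D^b$ consists locally of the sequences with bounded size and with range $O(h_j)$.

Conjugation by $e^{\varphi/h}$, for $\varphi$ holomorphic, preserves both sheaves. The ring $\mathcal D^\circ$ acts on each $\mathcal O^\circ(u)$, also in the presence of parameters. By transposition, it acts on the right on $\Omega^\circ=\mathcal O^\circ\otimes_{\mathcal O}\Omega^n_X$.

Let $\iota\colon X\to X\times X$ be the diagonal and $p_1,p_2$ the projections. Let $\mathcal K$ be the sheaf $\mathcal O^\circ_{X\times X}$ twisted by the $n$-forms of the second factor. The ring $\mathcal D^\circ$ acts on $\mathcal K$ on the left through the first factor and on the right through the second.

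**Lemma 3.3.**

1. *The Spencer complex $\mathcal D^\circ\otimes_{\mathcal O}\bigwedge^\bullet T_X$ resolves $\mathcal O^\circ$, and $\Omega^\circ\otimes_{\mathcal D^\circ}\mathcal O^\circ\cong R_X[n]$.*
2. *$\iota^!\mathcal K[n]\cong\mathcal D^\circ$ as bimodules. Moreover, $H^i(U,\mathcal D^\circ)=0$ for $i>0$ when $U$ is an open polydisc.*

*Proof.* (1) We may always assume that ranges are at least $h_j$. Then multiplication and division by $\partial_i$ on the right preserve the bounds that define $\mathcal D^\circ$. So $\partial_1,\dots,\partial_n$ is a regular sequence with quotient $\mathcal O^\circ$. The tensor product is the shifted de Rham complex of $\mathcal O^\circ$. The usual homotopy of the Poincaré lemma preserves subexponential growth.

(2) Use the coordinates $x$ and $z=y-x$. By Lemma 3.1 (2), the cohomology of $U\times\mathbb C^n_z$ with support in $\{z=0\}$ is computed by the Čech complex of the open sets $\{z_i\ne0\}$. Laurent decomposition in each $z_i$ is given by Cauchy integrals, so it preserves $\mathcal O^\circ$. Hence there is cohomology only in degree $n$.

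That cohomology consists of the series $\sum b_\alpha(x)z^{-\alpha-(1,\dots,1)}dy$ for which $\sup_\alpha|b_\alpha|r^{-|\alpha|}$ is subexponential for every $r>0$, uniformly on compact subsets of $U$. By the diagonal argument, this means that $\sum b_\alpha\partial^\alpha/\alpha!$ is a section of $\mathcal D^\circ$. The identification sends a kernel to the operator that it defines by the residue. So it is independent of coordinates and respects both actions. ∎

### 3.3 The functors $S$ and $\Theta$

For a complex $P$ of right $\mathcal D^\circ$-modules and a complex $F$ of $R_X$-modules, we put
$$S(P)=P\otimes_{\mathcal D^\circ}\mathcal O^\circ,\qquad\Theta(F)=\iota^!(F\boxtimes\Omega^\circ)[n].$$
Both functors preserve bounded complexes and negligible complexes. There are natural morphisms
$$P\longrightarrow\iota^!(p_1^{-1}P\otimes_{\mathcal D^\circ}\mathcal K)[n]\longleftarrow\Theta S(P).\tag{3.1}$$
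The first comes from Lemma 3.3 (2), and the second from multiplication $\mathcal O^\circ\boxtimes\Omega^\circ\to\mathcal K$.

We call $P$ *good* if both morphisms have negligible cones. This is a local condition, invariant under $\approx$, and $P$ is good if and only if $P/T$ is.

**Proposition 3.4.** *We have $S\Theta\cong\mathrm{id}$. Modulo negligible objects, $S$ is fully faithful on good complexes.*

*Proof.* Since $\mathcal O^\circ$ has a finite locally free resolution, tensoring with it commutes with $\iota^!$. Hence
$$S\Theta(F)\cong\iota^!(F\boxtimes R_X[n])[n]=\iota^!p_1^!F=F.$$
Thus $\Theta$ is injective on morphisms. On good complexes $\Theta S\cong\mathrm{id}$, so the composite of $S$ and $\Theta$ is bijective on morphisms. Therefore $S$ is bijective on morphisms. ∎

## 4 Full faithfulness

A *free complex* is a bounded complex $K$ of finite free right $\mathcal D^\circ$-modules. Its differential $d$ is a matrix of operators, and $S(K)=(\mathcal O^{\circ\bullet},d)$. The bullet indicates the appropriate number of copies in each degree. We show here that $K$ is good when $S(K)$ is finite.

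### 4.1 Standard windows

For $\rho,c>0$, let $W_{\rho,c}$ be the window on $\mathbb C^n$ with the convex weights
$$u_2=c\sum_i\max(|x_i|-\rho,0)-c\rho,\qquad u_1=\max(u_2,0).$$
It is supported in $\bar\Delta_{2\rho}$ and equals $\mathfrak m/T^{c\rho}\mathfrak m$ on $\Delta_\rho$. By Lemma 3.1 (1), for every $r\ge2\rho$ we have
$$\langle\mathcal O^\circ,W_{\rho,c}\rangle=Q:=\Gamma(\bar\Delta_r,\mathcal O^\circ(u_1))/\Gamma(\bar\Delta_r,\mathcal O^\circ(u_2)).$$
In particular, $Q$ does not depend on $r$. Multiplication by $e^{ax/h}$ gives
$$\langle S(K),W_{\rho,c}(a\cdot x)\rangle\cong(Q^\bullet,d^a),\qquad d^a=e^{-ax/h}\,d\,e^{ax/h}.\tag{4.1}$$
The same holds for germs of functions of an additional variable $y$. We abbreviate $\tau_a(F)=\langle F,W_{1,1}(a\cdot x)\rangle$.

### 4.2 A matrix model

For a sequence $B=(B_j)$ of normed spaces, let $B^\circ$ be the $R$-module of sequences with subexponential norm.

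**Lemma 4.1.** *Let $K$ be a free complex defined near $\bar\Delta_3$, and let $a\in\mathbb C^n$. There are acyclic complexes $B_j$ of finite-dimensional Hilbert spaces, with differentials of subexponential norm, such that*
$$\tau_a(S(K))\cong\mathfrak m\otimes B^\circ.$$
*The complex $B_j$ depends only on $a$, on $h_j$ and on the $j$-th term of $d$. With a parameter $y$, the corresponding complex is $\operatorname{colim}_{\mathcal H}\mathfrak m\otimes(B\otimes_{\mathbb C}\mathcal H)^\circ$, where $\mathcal H$ runs over the Bergman spaces of balls around $y$.*

*Proof.* Let $V_j$ be the space of polynomials of degree at most $A/h_j$, and let $\pi$ be the Taylor truncation onto $V_j$. The dimension of $V_j$ is polynomial in $1/h_j$. The norms $\sup_{\Delta_3}|f|e^{-u_i/h}$ are torus invariant, so $\pi$ has subexponential norm for each of them.

A section $f$ of $\mathcal O^\circ(u_1)$ over $\bar\Delta_3$ is bounded by $e^{2n/h}$. If $A$ is a large constant, Cauchy's inequalities give $|f-\pi f|\le e^{-2/h}$ on $\Delta_{5/2}$. Computing $Q$ with $r=2$, we see that $\pi$ acts on $Q$ as the identity.

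Let $V_{i,j}$ be $V_j$ with the Hilbert norm in which the monomials are orthogonal and $x^\alpha$ has norm $\sup_{\Delta_3}|x^\alpha|e^{-u_i/h}$. This agrees with the weighted supremum norm up to a polynomial factor in $1/h$. Enlarging the radius by $\eta$ changes it by a factor $e^{O(\eta)/h}$. Hence $Q=\mathfrak mV_1^\circ/\mathfrak mV_2^\circ$.

The matrix $\bar d=\pi d^a$ preserves both lattices and induces $d^a$ on $Q^\bullet$. So $\bar d$ has subexponential norm on each $V_i^\bullet$, and $\bar d^{\,2}$ has subexponential norm from $V_1^\bullet$ to $V_2^\bullet$. Put
$$B=V_1^\bullet\oplus V_2^{\bullet+1},\qquad D(v,w)=(\bar dv+w,\,-\bar d^{\,2}v-\bar dw).$$
Then $D^2=0$ identically, and $(v,w)\mapsto(0,v)$ is a contracting homotopy of each $B_j$. The projection $\mathfrak mB^\circ\to Q^\bullet$ is a surjective chain map. The same homotopy contracts its kernel. The argument is unchanged when the coefficients lie in $\mathcal H$. ∎

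By the singular value decomposition, each $B_j$ is an orthogonal sum of complexes $\mathbb C\xrightarrow{\sigma}\mathbb C$ with $\sigma>0$. We call these numbers the singular values of $B_j$.

**Lemma 4.2.** *Let $\delta>0$.*

1. *If $\tau_a(S(K))$ is almost finite, then the number of singular values below $e^{-\delta/h_j}$ is bounded for almost all $j$.*
2. *If $T^\delta$ kills the cohomology of $\tau_a(S(K))$, then all singular values are at least $e^{-2\delta/h_j}$ for almost all $j$. Conversely, this lower bound implies that $T^{2\delta}$ kills $\tau_a(S(K))$.*

*Proof.* (1) Otherwise some cohomology module $J$ surjects onto $(\mathfrak m/T^\delta\mathfrak m)^m$ for every $m$. Suppose $T^{\delta/3}J$ lies in a submodule with $m_0$ generators. Then some $m\times m$ matrix $T^{2\delta/3}(1+T^{\delta/3}C)$, with $C$ over $R$, has rank at most $m_0$. This is impossible for $m>m_0$.

(2) The smallest singular value $\sigma$ contributes a direct summand $\mathfrak m/\sigma\mathfrak m$ to the cohomology. Conversely, $B_j$ has a contracting homotopy of norm $1/\sigma$. ∎

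### 4.3 The Künneth formula

**Proposition 4.3.** *If $P$ is coherent and $S(P)$ is finite, then $P$ is good.*

*Proof.* Replacing $P$ by $P/T$ and working locally, we may assume that $P$ is a free complex $K$. After rescaling the coordinates, $K$ is defined near $\bar\Delta_3$. The first morphism of (3.1) is an isomorphism by Lemma 3.3 (2). For the second, it suffices to show that
$$S(K)\boxtimes\Omega^\circ\to(\mathcal K^\bullet,d)$$
has negligible cone. Restrict this morphism to $X\times\{y\}$ and apply $\tau_a$. By Lemma 4.1, we obtain $\mathfrak m$ tensored with the colimit of the maps
$$B^\circ\otimes\mathcal H^\circ\to(B\otimes_{\mathbb C}\mathcal H)^\circ.$$
Fix $\delta>0$. Write $B=B'\oplus B''$, where $B'$ collects the singular values below $e^{-\delta/h}$. By Lemma 4.2 (1), $B'$ has bounded dimension, so the map is an isomorphism on this summand. On $B''$, both sides are killed by $T^\delta$.

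Since $\delta$ is arbitrary, the cone is killed by $\tau_a$ for every $a$. By Lemma 2.5 (3), it is negligible on $\Delta_1\times\{y\}$. ∎

Propositions 3.4 and 4.3 prove that the functor of Theorem 1.2 is fully faithful.

## 5 Essential surjectivity

Let $F$ be finite. Choose a chart containing $\bar\Delta_2$, and extend $G=F\otimes W_{1,1}$ by zero to $\mathbb C^n$. Every $\hat G_a$ is almost finite, and $G\approx F/T$ on $\Delta_1$. We will find a free complex $K$ with $S(K)\approx G$ on $\Delta_1$.

### 5.1 Approximation by systems of bounded rank

Put $U=\Delta_5$. A free complex on $U$ is *admissible* if it is torsion and its solution complex is finite. The cone of a chain map between admissible complexes is admissible.

**Lemma 5.1.** *Let $\varepsilon>0$.*

1. *If $K,K'$ are admissible and $f\colon S(K)\to S(K')$ is a morphism in $\mu_R(T^*U)$, then $T^\varepsilon f$ is induced by a chain map.*
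2. *Every block on $U$ receives an $\varepsilon$-isomorphism from $S(K)$, for an admissible $K$ of total rank $2^{n+1}$ lying in a fixed range of degrees.*

*Proof.* (1) By full faithfulness and (2.1), $f$ comes from a morphism $\mathfrak e\otimes K=\mathfrak m\otimes K\to K'$. Compose it with $T^\varepsilon\colon K\to\mathfrak m\otimes K$. The result is a chain map, since $\mathcal D^\circ$ has no higher cohomology on $U$.

(2) Write the block as $\bigoplus_i(R/T^{b_i})\otimes\mathfrak m(-a_i\cdot x)$. Since $U$ is bounded, a small move of the $a_i$ changes it by an $\varepsilon$-isomorphism. So we may assume that their first coordinates $a_{i1}$ are distinct. By Lagrange interpolation, choose polynomials with $\psi_0(a_{i1})=T^{b_i}$ and $\psi_l(a_{i1})=a_{il}$ for $l\ge2$. Consider the Koszul complex over $R[\xi_1,\dots,\xi_n]$ of the $n+1$ elements
$$\prod_i(\xi_1-a_{i1}),\quad\xi_2-\psi_2(\xi_1),\ \dots,\ \xi_n-\psi_n(\xi_1),\quad\psi_0(\xi_1).$$
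It resolves $\bigoplus_iR/T^{b_i}$, where $\xi$ acts by $a_i$ on the $i$-th summand. It is torsion, because $T^{\max b_i}$ lies in the ideal generated by these elements.

Substitute $\xi=h\partial$ and shift by $-n$ to obtain $K$. Then $S(K)$ is the sum of the complexes $R/T^{b_i}\otimes\mathrm{DR}_{a_i}$. Here $\mathrm{DR}_a$ is the de Rham complex of $\mathcal O^\circ$ with differential $hd-a\,dx$. Multiplication by $e^{-ax/h}$ identifies $\mathfrak m\otimes\mathrm{DR}_a$ with the ordinary de Rham complex of $\mathcal O^\circ(-a\cdot x)$. The latter resolves $\mathfrak m(-a\cdot x)$. ∎

**Lemma 5.2.** *There are admissible complexes $K_m$, all with the same ranks, together with chain maps $g_m\colon K_m\to K_{m+1}$ and compatible morphisms $f_m\colon S(K_m)\to G|_U$ in $\mu_R(T^*U)$, with the following property. For all $a\in\mathbb C^n$ and $\delta>0$, the map $\tau_a(f_m)$ is a $\delta$-isomorphism when $m$ is large.*

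*Proof.* Start from Lemma 2.4 (4) and replace each block by means of Lemma 5.1 (2). Form the extensions by Lemma 2.1 with $\eta>0$, so that Lemma 5.1 (1) realizes each connecting morphism by a chain map. For all $c$ and $\varepsilon$, this gives an $\varepsilon$-isomorphism $S(K)\to G_c|_U$ with $K$ admissible. The total rank and the degrees of $K$ are bounded independently of $c$ and $\varepsilon$.

Passing to a subsequence, we get $\varepsilon_m$-isomorphisms $f_m'\colon S(K_m)\to G_{c_m}|_U$ with $c_m$ increasing to infinity, $\sum\varepsilon_m<\infty$, and constant ranks.

Map $f'_m$ further to $G_{c_{m+1}}$. After multiplication by $T^{\varepsilon_{m+1}}$, it factors through $f'_{m+1}$. By Lemma 5.1 (1), there is a chain map $g_m$ with $f_{m+1}'S(g_m)=T^{2\varepsilon_{m+1}}f_m'$. Put $\eta_m=2\sum_{l>m}\varepsilon_l$, and let $f_m$ be $T^{\eta_m}f_m'$ followed by $G_{c_m}\to G$. These morphisms are compatible. The last assertion follows from Lemma 2.4 (2). ∎

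### 5.2 The limit system

**Proposition 5.3.** *There is a free complex $K$ with $S(K)\approx G$ on $\Delta_1$.*

*Proof.* Let $d_m$ be the differential of $K_m$, and let $g_{m,m'}\colon K_m\to K_{m'}$ be the composite chain maps. Fix representing sequences for them near $\bar\Delta_4$.

Enumerate the pairs $(a,\delta)$ with $a\in\mathbb Q(i)^n$ and $\delta\in\mathbb Q_{>0}$. By Lemma 5.2, each pair has an index $m_0(a,\delta)$ such that $T^\delta$ kills $\tau_a(S(\operatorname{Cone}g_{m,m'}))$ whenever $m'\ge m\ge m_0(a,\delta)$.

Let $\mathsf P_l$ be the condition that the following hold at the index $j$, on $\Delta_{7/2}$, for all $m\le m'\le l$ and for the first $l$ pairs $(a,\delta)$.

1. We have $d_m^2=0$ and $d_{m'}g_{m,m'}=g_{m,m'}d_m$. If $m<m'$, then $g_{m,m'}=g_{m+1,m'}g_m$.
2. The entries of $d_m$ and $g_{m,m'}$ have range at most $1/l$ and size at most $e^{1/(lh_j)}$.
3. If $m\ge m_0(a,\delta)$, then the complex $B_j$ attached to $a$ and $\operatorname{Cone}g_{m,m'}$ has all singular values at least $e^{-2\delta/h_j}$.

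Each $\mathsf P_l$ holds for almost all $j$; for the third item this is Lemma 4.2 (2). Let $l(j)$ be given by the diagonal argument. Let $d$ and $\gamma_m$ be the sequences whose $j$-th terms are the $j$-th terms of $d_{l(j)}$ and $g_{m,l(j)}$.

The ranks are constant, so these are matrices of fixed size. By the second item, their entries lie in $\mathcal D^\circ$. By the first, $d$ is the differential of a free complex $K$ on $\Delta_{7/2}$, and the $\gamma_m\colon K_m\to K$ are compatible chain maps. By the third item and Lemma 4.2 (2), $T^{2\delta}$ kills $\tau_a(S(\operatorname{Cone}\gamma_m))$ for $m\ge m_0(a,\delta)$.

We thus obtain morphisms
$$G\longleftarrow\operatorname{hocolim}_mS(K_m)\longrightarrow S(K).$$
The functor $\tau_a$ commutes with colimits, so it kills both cones for every rational $a$. By Lemma 2.5 (3), both cones are negligible on $\Delta_1$. ∎

*Proof of Theorem 1.2.* Full faithfulness was proved in §4. Let $F$ be finite, and let $K$ be as in Proposition 5.3. On $\Delta_1$ we have $S(K)\approx F/T$. This is finite, so $K$ is good there by Proposition 4.3. Hence
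$$\Theta(F)/T\approx\Theta S(K)\approx K\quad\text{on }\Delta_1.$$
So $\Theta(F)$ is coherent. Finally, $S\Theta(F)\cong F$ by Proposition 3.4. ∎

## 6 Sheaf quantizations associated to holonomic systems

This section shows that holonomic systems belong to the correspondence, and computes their microlocal invariants.

### 6.1 Holonomic $\hbar$-systems

For $P\in\mathcal D^b$, the limit
$$\sigma(P)(x,\xi)=\lim_je^{-\xi x/h_j}P_j(e^{\xi x/h_j})$$
is holomorphic in $x$ and entire in $\xi$. Since $P$ has range $O(h)$, Taylor's formula gives
$$\lim e^{-\varphi/h}P(e^{\varphi/h}f)=\sigma(P)(x,d\varphi)\lim f$$
for holomorphic $\varphi$ and any bounded sequence $f$ of holomorphic functions. Hence $\sigma$ is a coordinate-independent ring homomorphism to the functions on $T^*X$. Conjugation by $e^{\varphi/h}$ translates it by $d\varphi$.

**Definition 6.1.** An *$\hbar$-system* is a bounded complex $N$ of left $\mathcal D^b$-modules that is locally quasi-isomorphic to a bounded complex of finite free modules. Its *symbol* $\sigma(N)$ is its extension of scalars to $\mathcal O_{T^*X}$. We put $\operatorname{supp}N=\operatorname{supp}\sigma(N)$, and we call $N$ *holonomic* if this analytic set has dimension at most $n$. We also put
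$$\operatorname{Sol}(N)=R\mathcal Hom_{\mathcal D^b}(N,\mathcal O^\circ)=S(N^\vee),\qquad N^\vee=R\mathcal Hom_{\mathcal D^b}(N,\mathcal D^\circ).$$

There are two main examples.

1. (Differential equations) The substitution $\hbar\mapsto(\hbar_j)$ maps $\mathcal D^\hbar_X$ to $\mathcal D^b$, and $\sigma(\hbar\partial)=e^{i\theta}\xi$. Coherent $\mathcal D^\hbar_X$-modules have finite free resolutions locally, so they define $\hbar$-systems. If $M$ has no $\hbar$-torsion, its symbol is $M/\hbar M$ rotated by $e^{-i\theta}$.
2. (Difference equations) The shifts $x_i\mapsto x_i+\hbar$ and $x_i\mapsto e^\hbar x_i$ have size $1$ and range $O(h)$. So the quantum torus over $\mathbb C[q^{\pm1}]$, with $q=e^\hbar$, maps to $\mathcal D^b$ on $(\mathbb C^\times)^n$. Its finitely generated modules have finite free resolutions [MR01, Chapter 12], so they define $\hbar$-systems. The support is the preimage of the classical limit under the covering $T^*(\mathbb C^\times)^n\to(\mathbb C^\times)^{2n}$.

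**Theorem 6.2.** *Let $N$ be an $\hbar$-system.*

1. *$\mu\mathrm{supp}(\operatorname{Sol}N)\subset\operatorname{supp}N$.*
2. *Let $\Gamma$ be the graph of $d\varphi$, with $\varphi$ holomorphic, and let $z$ be an isolated point of $\Gamma\cap\operatorname{supp}N$. The microstalk $m_\varphi(\operatorname{Sol}N)$ at $z$ is represented by a complex with underlying graded space*
$$k\otimes_{\mathbb C}\mathcal Ext^\bullet_{\mathcal O_{T^*X}}(\sigma(N),\mathcal O_\Gamma)_z.$$
3. *If $N$ is holonomic, then $\operatorname{Sol}(N)$ is finite.*

### 6.2 Division

Let $\mathcal O_0=\mathbb C\{x\}$, and define $\mathsf q_if=(f-f|_{x_i=0})/x_i$. Let $\mathfrak A$ be the algebra of operators generated by $\mathcal O_0$ and $\mathsf q_1,\dots,\mathsf q_n$. It contains the maps that extract a Taylor coefficient. The next lemma is an elementary substitute for Malgrange's theorem on privileged neighborhoods [Mal76].

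**Lemma 6.3.** *Let $(C,d_0)$ be a bounded complex of finite free $\mathcal O_0$-modules with finite-dimensional cohomology $H$. There are chain maps $\mathsf i\colon H\to C$ and $\mathsf p\colon C\to H$, and a homotopy $s$, such that*
$$\mathsf p\mathsf i=1,\qquad d_0s+sd_0=1-\mathsf i\mathsf p,\qquad s^2=0,\quad s\mathsf i=0,\quad\mathsf ps=0.$$
*The entries of $s$ lie in $\mathfrak A$, and $\mathsf p$ depends on finitely many Taylor coefficients.*

*Proof.* The module $H^0\operatorname{End}_{\mathcal O_0}(C)$ has finite length. So for large $m$ there are $\mathcal O_0$-linear homotopies $\kappa_i$ with $[d_0,\kappa_i]=x_i^m$. The chain map $e_i=1-[d_0,\kappa_i\mathsf q_i^m]$ kills $x_i^mC$ and commutes with $x_l$ for $l\ne i$. Hence $e=e_n\cdots e_1$ factors as
$$C\xrightarrow{\ \pi\ }C'=C/(x_1^m,\dots,x_n^m)C\xrightarrow{\ \bar e\ }C.$$
Moreover, $1-e=[d_0,s']$ with $s'$ over $\mathfrak A$.

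Choose $\mathsf i$ by taking representative cocycles. Choose a chain map $\mathsf p'\colon C'\to H$ that induces the same map on cohomology as $\bar e$. Over a field, $\bar e-\mathsf i\mathsf p'$ is then null-homotopic, say by $s''$. Put $\mathsf p=\mathsf p'\pi$ and $s=s'+s''\pi$. The first two identities hold. To obtain the others, replace $s$ by $(1-\mathsf i\mathsf p)s(1-\mathsf i\mathsf p)$, and then by $sd_0s$. ∎

### 6.3 Perturbation

Let $d$ be a differential with entries in $\mathcal D^b$, defined near $0$, and put $d_0=\sigma(d)(x,0)$. We assume that $d_0$ is exact away from the origin, and we apply Lemma 6.3 to it. Put $Q_0=\mathcal O_0^\circ/\mathfrak m\mathcal O_0^\circ$, where $\mathcal O^\circ_0$ is the stalk at the origin.

**Lemma 6.4.** *For every small $\rho$ there is $c>0$ with the following property. If $Q$ is the module attached to $W_{\rho,c}$ and $a\in A_c$, then $1+s(d^a-d_0)$ is bijective on $Q^\bullet$. In addition, $1+s(d-d_0)$ is bijective on $Q_0^\bullet$.*

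*Proof.* Take $\rho$ so small that all coefficients are defined near $\bar\Delta_{5\rho}$. Let $u$ be one of $u_1,u_2,0$. For $2\rho\le r\le4\rho$, put $\|f\|_r=\sup_{\Delta_r}|f|e^{-u/h}$.

The weight $u$ is nondecreasing in each $|x_i|$, and it is independent of $x_i$ where $|x_i|\le\rho$. So $\|\mathsf q_if\|_r\le(2/\rho)\|f\|_r$. This is immediate where $|x_i|\ge\rho$, and follows elsewhere from the maximum principle. Therefore $\mathfrak A$ acts on $Q$, and $s$ is bounded by a constant independent of $c$, $r$ and $j$.

On a polydisc of radius $h/c$, the weight differs from its value at the center by at most $nh$. Cauchy's inequalities give
$$\|\partial^\alpha f/\alpha!\|_{r-h/c}\le e^n(c/h)^{|\alpha|}\|f\|_r.$$
The coefficients of $d^a$ satisfy $|b_\alpha|\le C(Ch)^{|\alpha|}$, uniformly for small $a$. Moreover, $b_0$ converges to $\sigma(d)(x,a)=d_0+O(c)$. Put $E=s(d^a-d_0)$. For almost all $j$ we obtain
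$$\|Ef\|_{r-h/c}\le C'c\,\|f\|_r,$$
with $C'$ independent of $c$ when $c$ is small. Fix $c$ with $C'c\le e^{-2}$, and put $\nu=\lfloor c\rho/h\rfloor$. Then
$$\Big\|\sum_{i<\nu}(-E)^if\Big\|_{3\rho}\le2\|f\|_{4\rho},\qquad\|E^\nu f\|_{3\rho}\le e^2e^{-2c\rho/h}\|f\|_{4\rho}.$$
By the first estimate, the truncated series acts on $Q^\bullet$. Since $u_1\le u_2+c\rho$, the second estimate shows that $E^\nu$ acts by zero. So the truncated series is inverse to $1+E$.

For $Q_0$, use $u=0$ and $a=0$, and take $\rho$ small enough for the given germs. The same estimates give injectivity and surjectivity. ∎

**Proposition 6.5.** *The complexes $(Q^\bullet,d^a)$ for $a\in A_c$, and $(Q_0^\bullet,d)$, are quasi-isomorphic to complexes with underlying graded modules*
$$H\otimes_{\mathbb C}\mathfrak m/T^{c\rho}\mathfrak m\qquad\text{and}\qquad H\otimes_{\mathbb C}k,$$
*respectively.*

*Proof.* Let $(Y,D)$ be either complex, and put $I=sY$. By Lemma 6.3, $\ker s=I\oplus\operatorname{im}\mathsf i$. On $I$ we have $sD=1+s(D-d_0)$. This operator is bijective on $Y$, and it and its inverse preserve $I$. So $sD\colon I\to I$ is bijective, and
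$$Y=DI\oplus I\oplus\operatorname{im}\mathsf i.$$
The subcomplex $I\oplus DI$ is acyclic. The quotient is identified with $\operatorname{im}\mathsf i$, which is $H$ tensored with the module of constants. That module is $\mathfrak m/T^{c\rho}\mathfrak m$ for $Q$, and $k$ for $Q_0$. ∎

### 6.4 Microlocalization

**Lemma 6.6.** *The microstalk $m_0(\mathcal O^\circ)$ at the origin is $Q_0$, placed in degree $0$.*

*Proof.* The stalk of $(\mathcal O^\circ)^\natural[-1]$ at $(0,0)$ is $\mathfrak m\mathcal O_0^\circ$. By (∗) and Lemma 3.1 (1), its cohomology on $\bar\Delta_r\times(-\eta,0)$ is
$$R\lim_m\Gamma(\bar\Delta_r,\mathcal O^\circ(1/m)).$$
In the colimit over $r\to0$, the groups $\lim$ give $\mathcal O_0^\circ$.

We claim that the groups $\lim^1$ give zero. Let $f_m\in\Gamma(\bar\Delta_r,\mathcal O^\circ(1/m))$. By the diagonal argument, choose $l(j)\le1/h_j$, tending to infinity, such that $|f_{m,j}|\le e^{1/(mh_j)}$ on $\Delta_r$ for all $m\le l(j)$. Then $g_m=\sum_{m\le i\le l(j)}f_i$ is a section of $\mathcal O^\circ(1/m)$ on every smaller polydisc, and $g_m-g_{m+1}=f_m$. This proves the claim.

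The microstalk is therefore the fiber of $\mathfrak m\mathcal O_0^\circ[1]\to\mathcal O_0^\circ[1]$. ∎

*Proof of Theorem 6.2.* Put $F=\operatorname{Sol}(N)$, and let $z=(0,d\varphi(0))$. Suppose that near $z$ the graph $\Gamma$ meets $\operatorname{supp}N$ at most in $z$. Multiplication by $e^{\varphi/h}$ identifies $F(\operatorname{Re}\varphi)$ with $(\mathfrak m\mathcal O^{\circ\bullet},d)$, where $d$ is the differential conjugated by $e^{\varphi/h}$. Its symbol $d_0$ on the zero section computes $R\mathcal Hom(\sigma(N),\mathcal O_\Gamma)$. So §6.3 applies, with $H=\mathcal Ext^\bullet(\sigma(N),\mathcal O_\Gamma)_z$.

If $z\notin\operatorname{supp}N$, then $H=0$. Part (1) follows from (4.1), Proposition 6.5 and Lemma 2.5 (2). Part (2) follows from Lemma 6.6 and Proposition 6.5.

For (3), let $z$ be any point of $T^*X$. The projectivized tangent cone of $\operatorname{supp}N$ at $z$ has dimension at most $n-1$. The symplectic group acts transitively on $\mathbb P^{2n-1}$, so a generic Lagrangian subspace avoids this set. Such a subspace is a graph. Hence there is a quadratic polynomial $\varphi_z$ to which the first paragraph applies.

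By Proposition 6.5 and Lemma 2.5 (1), there are $c_z,\varepsilon_z>0$ and a neighborhood $V_z$ of the base point of $z$ with the following property:

(†) $\langle F,W''(\operatorname{Re}\varphi_z)\rangle$ is almost finite whenever $W''$ is supported in $V_z$, has height at most $\varepsilon_z$, and has slope less than $c_z$.

Now let $W$ be a window with smooth weights, supported in a chart. Put $w=u_1-u_2$ and $u^\lambda=u_2+\lambda w$ for $0\le\lambda\le1$. The graphs of the $du^\lambda$ over $\operatorname{supp}w$ form a compact set. Cover it by finitely many of the open sets
$$\{(x,\xi):x\in V_z,\ |\xi-d\varphi_z(x)|<c_z/2\}.$$
Choose a partition of unity $\chi_1,\dots,\chi_l$ near $\operatorname{supp}w$, subordinate to small balls. Take the balls so small that the graph of each $du^\lambda$ over each ball lies in one of these open sets.

Pass from $u_2$ to $u_1$ by adding $\chi_1w/m,\dots,\chi_lw/m$ in turn, and repeating this $m$ times. For large $m$, every intermediate weight is $C^1$-close to some $u^\lambda$. So each step is a window of the form (†), after a Lipschitz extension of its weights from the ball. These steps filter $W$, and hence $\langle F,W\rangle$ is almost finite. We conclude by Lemma 2.3. ∎

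*Proof of Theorem 1.1.* Finiteness and the inclusion $\mu\mathrm{supp}(\operatorname{Sol}M)\subset e^{-i\theta}\Lambda$ follow from Theorem 6.2. By Gabber's theorem [Gab81], $\Lambda$ is involutive, so it has pure dimension $n$.

At a generic point of a component, $\Lambda$ is smooth and $M/\hbar M$ is Cohen–Macaulay. Take $\Gamma$ transverse to $e^{-i\theta}\Lambda$ at the corresponding point. Then $\mathcal Ext^\bullet(\sigma(M),\mathcal O_\Gamma)$ is concentrated in degree $n$ and has dimension $m$. By Theorem 6.2 (2), the microstalk is $k^m[-n]$. It is nonzero, and the microsupport is closed. So the microsupport is all of $e^{-i\theta}\Lambda$. ∎

*Proof of Corollary 1.3.* The complexes $M^\vee$ and $N^\vee$ are locally free complexes, and their solution complexes are finite by Theorem 6.2 (3). Duality gives $R\mathrm{Hom}(M^\circ,N^\circ)\cong R\mathrm{Hom}(N^\vee,M^\vee)$. Now apply Theorem 1.2 and (2.1). ∎

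## 7 Flat $\hbar$-connections

We finish with the case of connections and its relation to exact WKB analysis. A holomorphic flat $\hbar$-connection is a $\mathcal D^\hbar_X$-module structure on $\mathcal E[\hbar]$, where $\mathcal E$ is a holomorphic vector bundle. Its support is finite over $X$, so it is holonomic.

*Proof of Corollary 1.4.* Let $\mathcal E$ and $\mathcal E'$ be the bundles of $M$ and $N$. A local fundamental solution matrix $g$ of $N$ satisfies $\|g(x)g(y)^{-1}\|\le e^{C|x-y|/h}$, by Grönwall's inequality. So conjugation by $g$ preserves matrices over $\mathcal D^\circ$. It turns the Spencer complex of $N$ into that of a trivial connection. By Lemma 3.3 (1), $N^\circ\cong\mathcal O^\circ\otimes_{\mathcal O}\mathcal E'$.

Hence $R\mathrm{Hom}_{\mathcal D^\circ}(M^\circ,N^\circ)$ is the de Rham cohomology of $\mathcal Hom(\mathcal E,\mathcal E')$ with coefficients in $\mathcal O^\circ$. For a vector bundle $\mathcal V$ on the compact manifold $X$, the Green operator of the Dolbeault complex is independent of $j$ and continuous on smooth forms. It gives
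$$R\Gamma(X,\mathcal O^\circ\otimes_{\mathcal O}\mathcal V)\cong R\otimes_{\mathbb C}R\Gamma(X,\mathcal V).$$
Applying this to each term of the de Rham complex, we obtain
$$R\mathrm{Hom}_{\mathcal D^\circ}(M^\circ,N^\circ)\cong R\otimes_{\mathbb C[\hbar]}R\mathrm{Hom}_{\mathcal D_X^\hbar}(M,N).$$
Every nonzero polynomial in $\hbar$ is a unit of $R$. So this complex is a finite sum of shifts of $R$.

The proof of Lemma 6.6 in dimension zero gives $R\mathrm{Hom}_R(\mathfrak m,R)=R$. Therefore $R\mathrm{Hom}_R(\mathfrak e,R)$ is the $T$-adic completion $\hat R$. The result follows from (2.1) and Corollary 1.3. ∎

**Remark 7.1.** Suppose that on some open set a connection $M$ has a fundamental solution matrix $V\operatorname{diag}(e^{f_i/\hbar})$, with $V$ and $V^{-1}$ subexponential. The gauge transformation $V$ then gives
$$\operatorname{Sol}(M)\approx\bigoplus_i\mathfrak m\big(-\operatorname{Re}(e^{-i\theta}f_i)\big).$$
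Borel-summed WKB solutions have this form on each Stokes region, and two such decompositions are related by the connection matrix. This is the gluing rule of [Kuw20]. Thus exact WKB analysis, where it applies, computes the sheaf $\operatorname{Sol}(M)$, which exists at every phase.
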